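# The sample complexity of estimating high-dimensional log-concave distributions in Wasserstein distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The available guarantees for estimating a general log-concave distribution on $\mathbb R^d$ require a sample size exponential in $d$. We show that under Wasserstein loss, $\exp(\tilde\Theta(\sqrt d))$ observations are necessary and sufficient for any fixed accuracy. More precisely, over the log-concave distributions with second moment at most $d$, the minimax risk from $n\le e^{d/8}/4$ observations is $\sqrt d/\log n$, up to a factor of order $\log(ed/\log n)$. The upper bound rests on a sharp dimension-free Sobolev inequality for the optimal transport map from the Gaussian, and on tests built from the Moreau–Yosida approximation of transport potentials.

## 1. Introduction

Log-concavity is a standard nonparametric assumption for multivariate data. It covers Gaussian and exponential laws, uniform laws on convex bodies, and many posterior distributions. In fixed dimension the estimation problem is well understood. For $d\ge2$ the minimax squared Hellinger risk is $n^{-2/(d+1)}$ up to logarithms (Kim and Samworth (2016); Kur et al. (2019)). See also Diakonikolas et al. (2017) for total variation, and Barber and Samworth (2021) for bounds through the Wasserstein continuity of the log-concave projection. These rates carry no information when $n=e^{o(d)}$.

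When the aim is to generate new draws that resemble the data, a natural loss is the Wasserstein distance. The known rates again need exponentially many observations. The empirical measure converges at rate $n^{-1/d}$ (Dudley (1969); Fournier and Guillin (2015)), and smoothness of order $s$ only improves the exponent to $(s+1)/(d+2s)$ (Niles-Weed and Berthet (2022)). By the Gaussian rate-distortion bound, every distribution with $n$ atoms is at $W_2$-distance at least $\sqrt d\,n^{-1/d}$ from the standard Gaussian. For $n=e^{o(d)}$, the empirical measure is thus asymptotically no better than a point mass at the origin.

Subexponential sample sizes are known in special cases. Klivans et al. (2008) learn convex sets under the Gaussian measure from $\exp(\tilde O(\sqrt d))$ examples, and Kontonis et al. (2019) treat Gaussians truncated to sets of non-negligible mass. Both use a Gaussian reference measure with respect to which the unknown function is bounded, and a general log-concave distribution has no such reference. We know of no published result that determines the growth of the sample complexity with $d$ for the whole class.

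### 1.1. Main contribution

We determine this growth up to a logarithmic factor in the exponent. Let $R_p(n,d)$ be the minimax $W_p$-risk over the log-concave distributions with second moment at most $d$, a class that contains all the isotropic ones. We prove (Corollary 10) that for $2\le n\le e^{d/8}/4$,

$$
c\,\frac{\sqrt d}{\log n}\;\le\;R_1(n,d)\;\le\;R_2(n,d)\;\le\;C\,\frac{\sqrt d}{\log n}\,\log\frac{ed}{\log n}. \tag{1}
$$

Accuracy $\varepsilon$ therefore costs $\exp(\tilde\Theta(\sqrt d/\varepsilon))$ observations. No smoothness, strong convexity or condition on the support is assumed. The upper bound is also of the right order when $n$ is a fixed power of $d$, so its last factor cannot simply be deleted.

The main step is Theorem 1. It shows that the optimal transport map from the Gaussian to any log-concave distribution is within relative error $1/(\sqrt3\,k)$ of a polynomial of degree $k$, in every dimension. Low-degree approximation of an exact sampler, viewed as a function of independent noise, was recently used by Liu and Yin (2026) for approximate counting. The inequality here is of a different kind, and comes from the Monge–Ampère equation.

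After fixing notation, we present the approximation theorem in Section 2 and the tests in Section 3. Section 4 contains the estimator and the lower bounds, and Section 5 lists what remains open. The proofs are in the Appendix.

### 1.2. Notation

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\mu(f)=\int f\,d\mu$. The letters $c,C,C_0,\dots$ denote positive universal constants, and $c,C$ may change from line to line. For $p\in\{1,2\}$, $W_p(\mu,\nu)$ is the infimum of $(\mathbb E|X-Y|^p)^{1/p}$ over the couplings of $\mu$ and $\nu$. The total variation distance is $\mathrm{TV}(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|$.

The standard Gaussian measure on $\mathbb R^d$ is $\gamma$, and $\|\cdot\|$ is the norm of $L^2(\gamma;\mathbb R^d)$. Each $F$ in this space has an orthogonal Hermite expansion $F=\sum_{j\ge0}F_j$, with $F_j$ of degree $j$. We set $\Pi_kF=\sum_{j\le k}F_j$. If $F$ is smooth and $F,DF,D^2F$ are square integrable, then

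$$
\gamma(|DF|^2)=\sum_j j\|F_j\|^2,\qquad \gamma(|D^2F|^2)=\sum_j j(j-1)\|F_j\|^2. \tag{2}
$$

Let $\mathcal L_d$ be the set of log-concave probability measures $\mu$ on $\mathbb R^d$ with $\int|x|^2d\mu\le d$. We define

$$
R_p(n,d)=\inf_{\hat\mu}\ \sup_{\mu\in\mathcal L_d}\mathbb E\,W_p(\hat\mu,\mu),
$$

where $\hat\mu$ ranges over all estimators based on $n$ independent draws from $\mu$.

## 2. Log-concave distributions as images of the Gaussian

By the theorem of Brenier (1991), every $\mu$ with finite second moment is the image of $\gamma$ under the gradient of a convex function. This map, denoted $T^\mu$, is unique almost everywhere. Since $(T^\mu,T^\nu)$ is a coupling of $\mu$ and $\nu$,

$$
W_2(\mu,\nu)\le\|T^\mu-T^\nu\|. \tag{3}
$$

**Theorem 1.** *Let $\mu$ be a log-concave probability measure on $\mathbb R^d$, and $T=T^\mu$. Then*

$$
\sum_{j\ge2}j(3j-4)\|T_j\|^2\le\|T_1\|^2. \tag{4}
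$$

*In particular, for every integer $k\ge1$,*

$$
\|T-\Pi_kT\|^2\le\frac{\operatorname{tr}\operatorname{Cov}(\mu)}{3k^2}. \tag{5}
$$

*Proof.* See Section 6.1. ∎

**Remark 2.** By (2), inequality (4) says that $3\gamma(|D^2T|^2)\le\gamma(|DT|^2)$. The method of differentiating the Monge–Ampère equation twice is that of Caffarelli (2000). Its integrated form, and the diffusion operator in our proof, appear in Kolesnikov (2013, 2014) and Klartag and Kolesnikov (2015). What matters here is that (4) has no weight and no strong convexity constant.

**Example 3.** Let $\mu$ be uniform on $[0,1]^d$. Then $T(x)=(\Phi(x_1),\dots,\Phi(x_d))$, where $\Phi$ is the standard normal distribution function. Since $\int t^2\Phi'(t)^3dt=\frac13\int\Phi'(t)^3dt$, equality holds in (4).

Theorem 1 bounds the metric entropy of $\mathcal L_d$.

**Corollary 4.** *For every integer $k\ge1$ there is a finite set $\mathcal N_k\subset\mathcal L_d$ such that each $\mu\in\mathcal L_d$ is within $W_2$-distance $2\sqrt d/k$ of $\mathcal N_k$, and*

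$$
\log\#\mathcal N_k\le d\binom{d+k}{k}\log(2k+1).
$$

*Proof.* See Section 6.2. ∎

## 3. Tests based on the Moreau–Yosida approximation

We need to select an element of $\mathcal N_k$ from the data. Likelihood ratios are unsuitable, because the true distribution may be singular with respect to its nearest neighbor in $\mathcal N_k$. We look instead for a function whose mean separates two candidates and is stable under small perturbations in $W_2$. A transport potential separates them, but its curvature is bounded on one side only. We therefore regularize it.

For a proper, lower semi-continuous convex function $u$, the Moreau–Yosida approximation with unit parameter is

$$
\tilde u(y)=\min_x\Big[u(x)+\tfrac12|x-y|^2\Big].
$$

Denote the minimizer by $\operatorname{Prox}_u(y)$. We use three standard facts (Moreau (1965); Bauschke and Combettes (2011)):

- $\tilde u$ is finite and differentiable, with $\nabla\tilde u(y)=y-\operatorname{Prox}_u(y)$;
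- the map $y\mapsto y-2\operatorname{Prox}_u(y)$ is 1-Lipschitz;
- $\operatorname{Prox}_u(x+x')=x$ whenever $x'\in\partial u(x)$.

Let $\nu_0,\nu_1$ have finite second moments, and let $(X_0,X_1)$ be an optimal coupling for $W_2$. There is a function $u$ as above with $X_1\in\partial u(X_0)$ almost surely (Villani (2009), Theorem 5.10). Define

$$
\psi(x)=\tfrac12\big[\tilde u(2x)-\tilde u(0)-|x|^2\big]. \tag{6}
$$

**Proposition 5.** *Set $w=W_2(\nu_0,\nu_1)$. The gradient of $\psi$ is 1-Lipschitz, and for $i\in\{0,1\}$,*

$$
\nu_1(\psi)-\nu_0(\psi)\ge\frac{w^2}4,\qquad \nu_i(|\nabla\psi|^2)\le w^2. \tag{7}
$$

*Moreover, for every $\mu$ with finite second moment,*

$$
|\mu(\psi)-\nu_i(\psi)|\le w\,W_2(\mu,\nu_i)+\tfrac12W_2(\mu,\nu_i)^2. \tag{8}
$$

*Proof.* See Section 6.3. ∎

**Remark 6.** The existence of a function with 1-Lipschitz gradient that satisfies the first inequality in (7) amounts to the comparison of the Zolotarev and Wasserstein distances of Bołbotowski and Bouchitté (2025). We also need the second inequality, which makes the error in (8) proportional to $w$ rather than to $\sqrt d$.

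## 4. The minimax risk

### 4.1. The estimator

We use pairwise testing on a net, in the manner of Birgé (1983), with median-of-means estimates (see Lugosi and Mendelson (2019)). Fix $k\ge1$ and set $\eta=\sqrt d/k$. For each unordered pair of distinct $\nu,\nu'\in\mathcal N_k$, fix an ordering, and let $\psi_{\nu\nu'}=\psi_{\nu'\nu}$ be the function (6).

Take $J=\lceil8\log(2k(\#\mathcal N_k)^2)\rceil$ disjoint groups of $\lceil4\kappa^2k^4\rceil$ observations each, where $\kappa$ is the universal constant in (14) below. Let $\hat m(\psi)$ be a median of the $J$ group averages of $\psi$. Call $\nu\in\mathcal N_k$ *accepted* if

$$
|\hat m(\psi_{\nu\nu'})-\nu(\psi_{\nu\nu'})|\le2\eta\,W_2(\nu,\nu')+3\eta^2\qquad\text{for all }\nu'\in\mathcal N_k\setminus\{\nu\}. \tag{9}
$$

The estimator $\hat\mu_k$ is the first accepted element in a fixed ordering of $\mathcal N_k$. If none is accepted, it is the first element of $\mathcal N_k$. In either case it is log-concave.

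**Theorem 7.** *There is a universal constant $C_0$ such that, for all $d,k\ge1$ and $n\ge C_0\,k^5d\binom{d+k}{k}$, the estimator $\hat\mu_k$ is well-defined and*

$$
\sup_{\mu\in\mathcal L_d}\mathbb E\,W_2(\hat\mu_k,\mu)\le\frac{22\sqrt d}{k}.
$$

*Proof.* See Section 6.4. ∎

### 4.2. Lower bounds

The next result holds for the weaker loss $W_1$, and on a small part of $\mathcal L_d$.

**Theorem 8.** *If $1\le n\le e^{d/8}/4$, then*

$$
R_1(n,d)\ge\frac{c\sqrt d}{\log(4n)}.
$$

*This remains true if $\mu\in\mathcal L_d$ is known to be the standard Gaussian conditioned on a convex set.*

*Proof.* See Section 6.5. ∎

The convex sets in the proof are products of balls of dimension about $\log n$, from which random caps are removed. Removing caps is a classical device, used for instance by Nazarov (2003), Klivans et al. (2008) and Kim and Samworth (2016). For polynomial sample sizes a different family gives more.

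**Theorem 9.** *For every $a>0$ there are $c_a>0$ and $d_a<\infty$ such that $R_1(n,d)\ge c_a\sqrt d$ whenever $d\ge d_a$ and $n\le d^a$.*

*Proof.* See Section 6.6. ∎

### 4.3. Sample complexity

Let $n_p(\varepsilon,d)$ be the smallest $n$ such that $R_p(n,d)\le\varepsilon$.

**Corollary 10.** *Let $p\in\{1,2\}$.*

1. *The bounds (1) hold for $2\le n\le e^{d/8}/4$.*
2. *For $d^{-1/2}\le\varepsilon\le c\sqrt d$,*
$$
c\,\frac{\sqrt d}{\varepsilon}\le\log n_p(\varepsilon,d)\le C\,\frac{\sqrt d}{\varepsilon}\,\log(2\varepsilon\sqrt d).
$$
3. *As $d\to\infty$, $R_p(n_d,d)=o(\sqrt d)$ if and only if $\log n_d/\log d\to\infty$.*

*Proof.* See Section 6.7. ∎

## 5. Further Discussion

The two sides of (1) agree up to constants when $\log n$ is proportional to $d$. By Theorem 9, the upper bound is also attained for $n=d^a$, up to a constant depending on $a$. In between, we do not know how much of the factor $\log(ed/\log n)$ is needed. For $\log n$ much larger than $d$, Theorem 7 still applies, but we do not claim that it is sharp.

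Our results concern the number of observations only. The estimator searches a very large net, and we leave open whether the same risk can be reached in time polynomial in $n$.

## 6. APPENDIX: Proof of the main results

### 6.1. Proof of Theorem 1

Call $\mu$ *regular* if it has a density $e^{-V}$ with $V\in C^\infty(\mathbb R^d)$ and $\alpha I\preceq D^2V\preceq\beta I$ for some $0<\alpha\le\beta<\infty$. We prove (4) for regular measures and then pass to the limit.

For regular $\mu$, write $T^\mu=\nabla\varphi$. We use two known results.

- The Brenier map between two smooth, everywhere positive densities on $\mathbb R^d$ is a smooth diffeomorphism. This is Caffarelli's regularity theory; see Cordero-Erausquin and Figalli (2019).
- The Brenier map from $e^{-V_0}$ to $e^{-V_1}$ is $\sqrt{\beta_0/\alpha_1}$-Lipschitz if $D^2V_0\preceq\beta_0I$ and $D^2V_1\succeq\alpha_1I$ (Caffarelli (2000); see Chewi and Pooladian (2023) for this form).

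Applying the second result to $T^\mu$ and to its inverse gives

$$
\beta^{-1/2}I\preceq D^2\varphi\preceq\alpha^{-1/2}I. \tag{10}
$$

These bounds serve only to justify an integration by parts.

**Lemma 11.** *If $\mu$ is regular, then $3\gamma(|D^3\varphi|^2)\le\gamma(|D^2\varphi|^2)$.*

*Proof.* Put $A=D^2\varphi$, and let $A^{ij}$ be the entries of $A^{-1}$. Subscripts on functions denote partial derivatives, and repeated indices are summed. Derivatives of $V$ are evaluated at $\nabla\varphi(x)$. The change of variables formula reads

$$
\log\det A=V(\nabla\varphi)-\tfrac12|x|^2+\text{const}.
$$

Differentiating in $x_k$ gives

$$
A^{ij}\varphi_{ijk}=V_i\varphi_{ik}-x_k. \tag{11}
$$

Define $Lf=A^{ij}f_{ij}-V_if_i$. By (11),

$$
\partial_jA^{ij}=-A^{ik}\varphi_{klj}A^{lj}=-V_i+A^{ik}x_k.
$$

Hence $Lf=\operatorname{div}(A^{-1}\nabla f)-\langle x,A^{-1}\nabla f\rangle$. For smooth $f$ and smooth compactly supported $g$, it follows that

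$$
\gamma(g\,Lf)=-\gamma\big(\langle A^{-1}\nabla f,\nabla g\rangle\big). \tag{12}
$$

Differentiating (11) in $x_l$ gives the matrix identity

$$
LA=G+A(D^2V)A-I,
$$

where $L$ acts entrywise, and the $(k,l)$ entry of $G$ is $\operatorname{tr}(A^{-1}A_kA^{-1}A_l)$.

Now let $F=\frac13\operatorname{tr}A^3$. Then $F_i=\operatorname{tr}(A^2A_i)$, and

$$
LF=\operatorname{tr}(A^2\,LA)+A^{ij}\operatorname{tr}\big((A_jA+AA_j)A_i\big).
$$

Fix a point, and choose orthonormal coordinates in which $A=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ at that point. Since $V$ is convex, $\operatorname{tr}(A^3(D^2V)A)\ge0$. Therefore

$$
LF\ge\sum_{i,j,k}\varphi_{ijk}^2\left(\frac{\lambda_k^2}{\lambda_i\lambda_j}+\frac{\lambda_i}{\lambda_k}+\frac{\lambda_j}{\lambda_k}\right)-\operatorname{tr}A^2.
$$

The three terms in parentheses are positive with product one, so their sum is at least 3. We obtain the coordinate-free inequality

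$$
LF\ge3|D^3\varphi|^2-|A|^2. \tag{13}
$$

For $R\ge1$, let $\chi$ be smooth and compactly supported, with $0\le\chi\le1$, $\chi=1$ on $\{|x|\le R\}$, and $|\nabla\chi|\le1/R$. Put $I_R=\gamma(\chi^2|D^3\varphi|^2)<\infty$. By (10), $|A^{-1}\nabla F|\le M|D^3\varphi|$ for a constant $M=M(\alpha,\beta,d)$. Multiply (13) by $\chi^2$, and apply (12) and the Cauchy–Schwarz inequality:

$$
3I_R\le\gamma(|A|^2)+\frac{2M}{R}\sqrt{I_R}.
$$

Thus $I_R$ is bounded in $R$. Letting $R\to\infty$ and using Fatou's lemma proves the claim. ∎

For regular $\mu$, Lemma 11 and (2) give

$$
3\sum_jj(j-1)\|T_j\|^2\le\sum_jj\|T_j\|^2<\infty,
$$

which rearranges to (4).

Now let $\mu$ be any log-concave probability measure, and let $s>0$. The convolution $\mu*N(0,sI)$ has a smooth positive density $e^{-V}$. It is log-concave by Prékopa's theorem. Also $D^2V\preceq I/s$, because $|x|^2/(2s)-V(x)$ is the logarithm of a Laplace transform and so is convex. Multiplying this density by $e^{-t|x|^2}$, $t>0$, and normalizing produces a regular measure. Letting $t\downarrow0$ and then $s\downarrow0$, we find regular measures $\mu_r$ with $W_2(\mu_r,\mu)\to0$.

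By the stability of optimal maps under weak convergence of the target (Villani (2009), Corollary 5.23), $T^{\mu_r}\to T^\mu$ in $\gamma$-probability. The second moments converge, so $\|T^{\mu_r}\|\to\|T^\mu\|$, and the convergence holds in $L^2(\gamma)$. Each Hermite component then converges, and (4) passes to the limit by Fatou's lemma.

Finally, $\|T_1\|^2\le\sum_{j\ge1}\|T_j\|^2=\operatorname{tr}\operatorname{Cov}(\mu)$. For $j\ge k+1$ we have $j(3j-4)\ge(k+1)(3k-1)\ge3k^2$. This gives (5). ∎

### 6.2. Proof of Corollary 4

Set $\eta=\sqrt d/k$. Suppose that $\mu,\nu\in\mathcal L_d$ and $W_2(\mu,\nu)>2\eta$. By (3), (5) and orthogonality,

$$
\|\Pi_kT^\mu-\Pi_kT^\nu\|^2>4\eta^2-\tfrac43\eta^2>\eta^2.
$$

These projections lie in the ball of radius $\sqrt d=k\eta$ of a Euclidean space of dimension $q=d\binom{d+k}k$. By comparison of volumes, an $\eta$-separated subset of this ball has at most $(2k+1)^q$ points. Take for $\mathcal N_k$ a subset of $\mathcal L_d$ of maximal cardinality with pairwise distances greater than $2\eta$. Maximality gives the covering property. ∎

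### 6.3. Proof of Proposition 5

We have

$$
\nabla\psi(x)=x-\operatorname{Prox}_u(2x)=\tfrac12\big[2x-2\operatorname{Prox}_u(2x)\big],
$$

which is 1-Lipschitz in $x$. Put $Y=(X_0+X_1)/2$ and $v=(X_1-X_0)/2$. Since $\operatorname{Prox}_u(2Y)=X_0$, we get $\nabla\psi(Y)=v$. Hence, almost surely,

$$
\psi(X_1)-\psi(X_0)=\int_{-1}^1\langle\nabla\psi(Y+tv),v\rangle\,dt\ge\int_{-1}^1(1-|t|)|v|^2dt=|v|^2,
$$

and $|\nabla\psi(X_i)|\le2|v|$. As $\mathbb E|v|^2=w^2/4$, this proves (7).

For (8), couple $X\sim\mu$ optimally with $X'\sim\nu_i$. Then

$$
|\psi(X)-\psi(X')|\le|\nabla\psi(X')|\,|X-X'|+\tfrac12|X-X'|^2.
$$

Take expectations, and use (7) and the Cauchy–Schwarz inequality. ∎

### 6.4. Proof of Theorem 7

Let $\mu\in\mathcal L_d$ and $\psi=\psi_{\nu\nu'}$. The $W_2$-diameter of $\mathcal L_d$ is at most $2\sqrt d$. Integrating $|\nabla\psi(0)|\le|\nabla\psi(x)|+|x|$ against $\nu$ and using (7) gives $|\nabla\psi(0)|\le3\sqrt d$. Since $\psi(0)=0$,

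$$
|\psi(x)|\le3\sqrt d\,|x|+\tfrac12|x|^2.
$$

A log-concave vector satisfies $(\mathbb E|X|^4)^{1/2}\le C\,\mathbb E|X|^2$ (Borell (1974)). Therefore, for a universal $\kappa$,

$$
\mu(\psi^2)^{1/2}\le\kappa d. \tag{14}
$$

By Corollary 4, the estimator uses $J\lceil4\kappa^2k^4\rceil\le C_0k^5d\binom{d+k}k$ observations, so it is well-defined.

By (14) and Chebyshev's inequality, each group average is within $d/k^2=\eta^2$ of $\mu(\psi)$ with probability at least $3/4$. Hoeffding's inequality then gives

$$
\mathbb P\big(|\hat m(\psi)-\mu(\psi)|>\eta^2\big)\le e^{-J/8}.
$$

Let $\mathcal E$ be the event that $|\hat m(\psi_{\nu\nu'})-\mu(\psi_{\nu\nu'})|\le\eta^2$ for all pairs. By the union bound, $\mathbb P(\mathcal E^c)\le1/k$.

Choose $\nu_\star\in\mathcal N_k$ with $W_2(\mu,\nu_\star)\le2\eta$. On $\mathcal E$, inequality (8) shows that $\nu_\star$ is accepted, so $\hat\mu_k$ is accepted too. Put $w=W_2(\hat\mu_k,\nu_\star)$. If $w>0$, apply (9) to both measures with their common test function. Together with (7), this gives

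$$
w^2/4\le4\eta w+6\eta^2,
$$

and so $w\le18\eta$. Thus $W_2(\hat\mu_k,\mu)\le20\eta$ on $\mathcal E$. The complement contributes at most $2\sqrt d/k=2\eta$ to the expectation. ∎

### 6.5. Proof of Theorem 8

Set $K=\lceil8\log(4n)\rceil$, so that $12\le K\le d$. We first work in $\mathbb R^K$. Put

$$
r=\sqrt K/2,\qquad h=r/K,\qquad b=r/2+h.
$$

Let $\pi$ be the standard Gaussian on $\mathbb R^K$ conditioned on $\{|x|\le r\}$. For $U$ uniform on the unit sphere, let $\sigma(t)=\mathbb P(U_1>t)$ and $\sigma_0=\sigma(1/2)$. The standard bound on spherical caps (Ball (1997), Lemma 2.2) gives

$$
\sigma_0\le e^{-K/8}\le1/(4n).
$$

Set $M=\lfloor1/(2\sigma_0)\rfloor$. Then $M\ge2$ and $1/4\le M\sigma_0\le1/2$.

Given unit vectors $\theta_1,\dots,\theta_M$, define $H_j=\{x:\langle\theta_j,x\rangle>b\}$ and

$$
f_j(x)=\Big[\min\Big\{\langle\theta_j,x\rangle-b,\ \min_{i\ne j}\big(b-\langle\theta_i,x\rangle\big)\Big\}\Big]_+.
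$$

Each $f_j$ is 1-Lipschitz. The set $\{f_j>0\}$ is contained in $H_j$ and meets no other $H_i$.

**Lemma 12.** *The vectors $\theta_j$ can be chosen so that $\sum_j\pi(f_j)\ge h/512$.*

*Proof.* Let $\rho=1-1/K$. By scaling,

$$
\pi(|x|\le\rho r)\le\rho^Ke^{(1-\rho^2)r^2/2}\le e^{-3/4}<\tfrac12.
$$

The density of $U_1$ is proportional to $(1-y^2)^{(K-3)/2}$. Substituting $y=1-(1-t)s$ shows that $\sigma(t)/(1-t)^{(K-1)/2}$ is proportional to

$$
\int_0^1\big[s(2-(1-t)s)\big]^{(K-3)/2}ds,
$$

which is nondecreasing in $t\in[0,1)$. Take $t=(b+h)/(\rho r)=(K+4)/(2K-2)$. Using $1-y\ge4^{-y}$ on $[0,1/2]$, we obtain

$$
\sigma(t)\ge\Big(1-\frac5{K-1}\Big)^{(K-1)/2}\sigma_0\ge\frac{\sigma_0}{32}.
$$

Draw the $\theta_j$ independently and uniformly, and fix $x$ with $\rho r\le|x|\le r$. We have $f_j(x)\ge h$ if $\langle\theta_j,x\rangle\ge b+h$ and $\langle\theta_i,x\rangle\le r/2$ for all $i\ne j$. This event has probability at least $(\sigma_0/32)(1-M\sigma_0)\ge\sigma_0/64$. Hence

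$$
\mathbb E\sum_j\pi(f_j)\ge\frac12\cdot Mh\cdot\frac{\sigma_0}{64}\ge\frac h{512},
$$

and some realization attains this bound. ∎

Fix such vectors. For $\omega\in\{0,1\}^M$, let $\pi_\omega$ be $\pi$ conditioned on the convex set $\bigcap_{j:\omega_j=1}H_j^c$. By rotation invariance $\pi(H_j)\le\sigma_0$, so this set has $\pi$-measure at least $1/2$.

Suppose that $\omega,\omega'$ differ only at $j$, with $\omega_j=0$ and $\omega'_j=1$. Then $\pi_{\omega'}$ is $\pi_\omega$ conditioned on $H_j^c$. Therefore

$$
\pi_\omega(f_j)\ge\pi(f_j),\qquad\pi_{\omega'}(f_j)=0,\qquad\mathrm{TV}(\pi_\omega,\pi_{\omega'})=\pi_\omega(H_j)\le2\sigma_0. \tag{15}
$$

Let $m=\lfloor d/K\rfloor\ge d/(2K)$. For $\Omega=(\omega^1,\dots,\omega^m)$, let $\mu_\Omega$ be the product of $\pi_{\omega^1},\dots,\pi_{\omega^m}$ and of the standard Gaussian on the remaining $d-mK$ coordinates. It belongs to $\mathcal L_d$, and it equals $\gamma$ conditioned on a convex set.

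Write $f_{l,j}$ for $f_j$ applied to the $l$-th block of coordinates. The sets $\{f_j>0\}$ are disjoint, so any signed sum $\sum_j\pm f_j$ is a difference of two maxima of 1-Lipschitz functions. Consequently any signed sum $\sum_{l,j}\pm f_{l,j}$ is $2\sqrt m$-Lipschitz. For every $\nu$ with finite first moment, it follows that

$$
W_1(\nu,\mu_\Omega)\ge\frac1{2\sqrt m}\sum_{l,j}|\nu(f_{l,j})-\mu_\Omega(f_{l,j})|. \tag{16}
$$

We conclude with Assouad's argument. Let $\hat\mu$ be an estimator, which we may assume has finite first moment. If $\Omega,\Omega'$ differ only at $(l,j)$, then (15) gives $\mathrm{TV}(\mu_\Omega^{\otimes n},\mu_{\Omega'}^{\otimes n})\le2n\sigma_0\le1/2$. Integrating the triangle inequality against the common part of these two laws yields

$$
\mathbb E_\Omega|\hat\mu(f_{l,j})-\mu_\Omega(f_{l,j})|+\mathbb E_{\Omega'}|\hat\mu(f_{l,j})-\mu_{\Omega'}(f_{l,j})|\ge\tfrac12\pi(f_j).
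$$

Average over $\Omega$, and apply (16) and Lemma 12:

$$
\max_\Omega\mathbb E_\Omega W_1(\hat\mu,\mu_\Omega)\ge\frac{\sqrt m}{8}\sum_j\pi(f_j)\ge\frac1{8192}\sqrt{\frac mK}\ge\frac{c\sqrt d}{K}.
$$

Since $K\le9\log(4n)$, the theorem follows. ∎

### 6.6. Proof of Theorem 9

Let $s=\lceil a\rceil+2$ and $m=\lfloor d/s\rfloor$. For an $s$-linear form $B$ on $\mathbb R^m$, let $\|B\|_{\rm op}$ be the supremum of $|B(v^1,\dots,v^s)|$ over unit vectors.

*A family of forms.* Let $B$ have independent uniform entries in $\{-1,1\}$. The unit sphere has a $1/(2s)$-net with at most $(1+4s)^m$ points, and $\|B\|_{\rm op}$ is at most twice the maximum over this net. For fixed unit vectors, $\mathbb P(|B(v^1,\dots,v^s)|>t)\le2e^{-t^2/2}$. So for some $\Lambda=\Lambda(s)$, at least half of the sign tensors satisfy

$$
\|B\|_{\rm op}\le\Lambda\sqrt m. \tag{17}
$$

A Hamming ball of radius $m^s/4$ contains a fraction at most $e^{-m^s/8}$ of all sign tensors. Greedy selection therefore gives a family $\mathcal B$ of at least $e^{m^s/8}/2$ forms satisfying (17), with $|B-B'|^2\ge m^s$ for distinct members.

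*The measures.* Let $Q$ be the product of $s$ centered balls of radius $2\sqrt m$ in $\mathbb R^m$. Set $\tau=1/(s2^s\Lambda)$, and for $x=(x^1,\dots,x^s)$ define

$$
h_B(x)=\tau\,m^{-(s-1)/2}B(x^1,\dots,x^s),\qquad\rho_B(dx)\propto e^{h_B(x)-|x|^2/2}\mathbf 1_Q(x)\,dx.
$$

For any real form satisfying (17), multilinearity gives, on $Q$,

$$
|h_B|\le\frac ms,\qquad|\nabla_{x^i}h_B|\le\frac{\sqrt m}{2s},\qquad-\tfrac14I\preceq D^2h_B\preceq\tfrac14I. \tag{18}
$$

Hence $\rho_B$ is log-concave. The Kullback–Leibler divergence between two such measures is at most $2\sup_Q|h_B-h_{B'}|\le2m$.

*Separation.* Under $\rho_B$, the law of $x^i$ given the other blocks is $N(y,I_m)$ conditioned on the ball of radius $2\sqrt m$, where $|y|\le\sqrt m/4$. By Markov's inequality, the conditioning event has probability at least $1-16/49>1/2$. Each unit linear functional of $x^i$ thus has conditional density at most $\sqrt{2/\pi}$. A real random variable with density at most $M$ has variance at least $1/(12M^2)$. So the conditional covariance of $x^i$ is at least $I/8$.

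Apply this bound successively to $x^1,\dots,x^s$. For any form $E$,

$$
\operatorname{Var}_{\rho_B}\big(E(x^1,\dots,x^s)\big)\ge\tfrac18\,\rho_B\big(|E(\cdot,x^2,\dots,x^s)|^2\big)\ge\dots\ge8^{-s}|E|^2.
$$

Take distinct $B,B'\in\mathcal B$, and put $g=h_B-h_{B'}$. The forms $B_t=tB+(1-t)B'$, $0\le t\le1$, satisfy (17). Hence

$$
\rho_B(g)-\rho_{B'}(g)=\int_0^1\operatorname{Var}_{\rho_{B_t}}(g)\,dt\ge\tau^28^{-s}m.
$$

By (18), $g$ is $\sqrt m$-Lipschitz on the convex set $Q$. Therefore $W_1(\rho_B,\rho_{B'})\ge\tau^28^{-s}\sqrt m$.

*Conclusion.* Scale these measures by $1/2$, and append $d-sm$ independent standard Gaussian coordinates. The resulting measures lie in $\mathcal L_d$ and have the same divergences. They are $\delta$-separated in $W_1$, with $\delta=\tau^28^{-s}\sqrt m/2$. Fano's inequality (see Tsybakov (2009), Chapter 2) gives

$$
R_1(n,d)\ge\frac\delta2\left(1-\frac{2mn+\log2}{m^s/8-\log2}\right).
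$$

For $n\le d^a$ we have $mn\le d^{a+1}=o(m^s)$. The right side is thus at least $\delta/4$ for all large $d$. ∎

### 6.7. Proof of Corollary 10

We have $\binom{d+k}k\le(e(1+d/k))^k$ and $d\le(1+d/k)^k$. Theorem 7 therefore implies that, for a universal $C_1$,

$$
\log n\ge C_1k\log(e+d/k)\quad\Longrightarrow\quad R_2(n,d)\le22\sqrt d/k. \tag{19}
$$

*Part 1.* The lower bound is Theorem 8, since $\log(4n)\le3\log n$ for $n\ge2$. The middle inequality follows from $W_1\le W_2$.

For the upper bound, put $\ell=\log n$, $\lambda=\log(ed/\ell)\ge1$ and $x=c_1\ell/\lambda$, with $c_1\in(0,1)$. If $x<1$, the point mass at the origin has risk at most $\sqrt d\le\sqrt d/x$. Otherwise let $k=\lfloor x\rfloor$. The function $t\mapsto t\log(e+d/t)$ is increasing, and $x\le d$. Hence

$$
k\log(e+d/k)\le x\log(2ed/x)\le c_1\ell\,\big(2+\log(2/c_1)\big).
$$

For a small universal $c_1$, this is at most $\ell/C_1$. Then (19) gives $R_2(n,d)\le44\sqrt d/x$.

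*Part 2.* The upper bound follows from (19) with $k=\lceil22\sqrt d/\varepsilon\rceil$. Conversely, suppose that $R_p(n,d)\le\varepsilon$. By Theorem 8,

$$
\log(4n)\ge\min\{d/8,\ c\sqrt d/\varepsilon\}.
$$

Since $\varepsilon\ge d^{-1/2}$, the right side is at least a constant multiple of $\sqrt d/\varepsilon$. The term $\log4$ is absorbed once $\varepsilon/\sqrt d$ is small enough.

*Part 3.* If $\log n_d/\log d\to\infty$, then for each fixed $k$ the condition in (19) holds for all large $d$. Hence $R_p(n_d,d)=o(\sqrt d)$. Otherwise $n_d\le d^a$ along a subsequence for some $a$, and Theorem 9 applies. ∎

## References

Ball, K. (1997). An elementary introduction to modern convex geometry. In *Flavors of Geometry*. Cambridge University Press.

Barber, R. F. and Samworth, R. J. (2021). Local continuity of log-concave projection, with applications to estimation under model misspecification. *Bernoulli* 27.

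Bauschke, H. H. and Combettes, P. L. (2011). *Convex Analysis and Monotone Operator Theory in Hilbert Spaces*. Springer.

Birgé, L. (1983). Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete* 65.

Bołbotowski, K. and Bouchitté, G. (2025). Sharp inequalities between Zolotarev and Wasserstein distances in $\mathcal P_2(\mathbb R^d)$. Preprint.

Borell, C. (1974). Convex measures on locally convex spaces. *Ark. Mat.* 12.

Brenier, Y. (1991). Polar factorization and monotone rearrangement of vector-valued functions. *Comm. Pure Appl. Math.* 44.

Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. *Comm. Math. Phys.* 214.

Chewi, S. and Pooladian, A.-A. (2023). An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. *C. R. Math.* 361.

Cordero-Erausquin, D. and Figalli, A. (2019). Regularity of monotone transport maps between unbounded domains. *Discrete Contin. Dyn. Syst.* 39.

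Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Learning multivariate log-concave distributions. *COLT*.

Dudley, R. M. (1969). The speed of mean Glivenko–Cantelli convergence. *Ann. Math. Statist.* 40.

Fournier, N. and Guillin, A. (2015). On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* 162.

Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. *Ann. Statist.* 44.

Klartag, B. and Kolesnikov, A. V. (2015). Eigenvalue distribution of optimal transportation. *Anal. PDE* 8.

Klivans, A. R., O'Donnell, R. and Servedio, R. A. (2008). Learning geometric concepts via Gaussian surface area. *FOCS*.

Kolesnikov, A. V. (2013). On Sobolev regularity of mass transport and transportation inequalities. *Theory Probab. Appl.* 57.

Kolesnikov, A. V. (2014). Hessian metrics, CD(K,N)-spaces, and optimal transportation of log-concave measures. *Discrete Contin. Dyn. Syst.* 34.

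Kontonis, V., Tzamos, C. and Zampetakis, M. (2019). Efficient truncated statistics with unknown truncation. *FOCS*.

Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

Liu, J. and Yin, Y. (2026). Approximating #BIS in $\exp(\tilde O(n^{1/3}))$ time. arXiv:2611.06657.

Lugosi, G. and Mendelson, S. (2019). Mean estimation and regression under heavy-tailed distributions: a survey. *Found. Comput. Math.* 19.

Moreau, J.-J. (1965). Proximité et dualité dans un espace hilbertien. *Bull. Soc. Math. France* 93.

Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*. Springer.

Niles-Weed, J. and Berthet, Q. (2022). Minimax estimation of smooth densities in Wasserstein distance. *Ann. Statist.* 50.

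Tsybakov, A. B. (2009). *Introduction to Nonparametric Estimation*. Springer.

Villani, C. (2009). *Optimal Transport: Old and New*. Springer.
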